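\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
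\renewcommand{\ge}{\geqslant}

\title{The mobility edge of sparse random digraphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The eigenvalues of the directed Erd\H{o}s--R\'enyi graph with fixed mean degree $d>1$ fill the disc of radius $\sqrt d$. We prove that its eigenvectors undergo a localization transition inside this disc, on the circle of radius $\sqrt{d_*}$, where $d_*<1$ solves $d_*e^{-d_*}=de^{-d}$. For $1<|\lambda|<\sqrt d$, every eigenvector is completely delocalized, with entries at most $n^{-1/2+o(1)}$. For $\sqrt{d_*}<|\lambda|<1$, every eigenvector is still spread over $n^{1-o(1)}$ vertices, and we compute the exponent of its largest entry. For $0<|\lambda|<\sqrt{d_*}$, a typical eigenvector is concentrated on a bounded number of vertices. Each phase contains a positive fraction of the eigenvalues. The results hold for every $d>1$.
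\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results.}

\subsection{Sparse random digraphs.}

Fix $d>1$ and set $p=d/n$. Let $G$ be the digraph on $[n]=\{1,\dots,n\}$ in which each of the $n^2$ possible arcs $x\to y$, loops included, is present independently with probability $p$. Let $A$ be its adjacency matrix. An \emph{eigenvector} is a right eigenvector, that is, a nonzero solution of
\begin{equation}\label{eq:eig}
\lambda\,\psi(x)=\sum_{y:\,x\to y}\psi(y)\qquad(x\in[n]).
\end{equation}
Since $A^\top$ has the same law as $A$, all our results also hold for left eigenvectors.

Let $\theta\in(0,1)$ be the survival probability of a Poisson$(d)$ branching process, so that $1-\theta=e^{-d\theta}$. We will use the conjugate parameter $d_*\in(0,1)$ and an exponent $\gamma$, defined by
\begin{equation}\label{eq:gamma}
d_*=d(1-\theta),\qquad \gamma(z)=\max\Big\{0,\ \frac{\ln|z|^2}{\ln d_*}\Big\}\quad(z\neq0).
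\end{equation}
Thus $\gamma$ vanishes outside the unit disc, and $\gamma(z)<1$ if and only if $|z|^2>d_*$.

\subsection{Statement of the theorems and illustrations.}

Our main result is a delocalization bound for all eigenvectors outside the circle of radius $\sqrt{d_*}$.

\begin{theorem}\label{thm:deloc}
Let $\cK$ be a compact subset of $\{z: d_*<|z|^2<d,\ |z|\neq1\}$ and let $\eps>0$. With high probability, every unit eigenvector $\psi$ of $A$ whose eigenvalue $\lambda$ lies in $\cK$ satisfies
\begin{equation}\label{eq:main}
\sum_{x\in X}|\psi(x)|^2\le n^{\eps}\Big(\frac{|X|}{n}\Big)^{1-\gamma(\lambda)}\qquad\text{for all }X\subset[n].
\end{equation}
In particular $\|\psi\|_\infty^2\le n^{-1+\gamma(\lambda)+\eps}$.
\end{theorem}

The next theorem shows that the range and the exponent are both sharp. Eigenvalues are counted with algebraic multiplicity.

\begin{theorem}\label{thm:loc}
Let $\cK\subset\mathbb C$ be compact and let $\delta>0$.
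\begin{enumerate}[(i)]
\item Suppose $\cK\subset\{0<|z|^2<d_*\}$. There is an integer $k$ such that, for large $n$ and with probability at least $1-\delta$, all but at most $\delta n$ of the eigenvalues in $\cK$ have a unit eigenvector $\psi$ with
\[
\max_{|X|\le k}\ \sum_{x\in X}|\psi(x)|^2\ge1-\delta .
\]
\item Suppose $\cK\subset\{d_*<|z|^2<1\}$. With high probability, all but at most $\delta n$ of the eigenvalues $\lambda\in\cK$ have a unit eigenvector with $\|\psi\|_\infty^2\ge n^{-1+\gamma(\lambda)-\delta}$.
\end{enumerate}
\end{theorem}

Finally, none of these statements is vacuous.

\begin{theorem}\label{thm:support}
For all $0<r_1<r_2<d$ there is $c>0$ such that, with high probability, at least $cn$ eigenvalues of $A$ satisfy $r_1<|\lambda|^2<r_2$.
\end{theorem}

The three theorems give the following phase diagram. For $d=2$, the three radii are approximately $0.64$, $1$ and $1.41$.

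\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
eigenvalue & typical $\|\psi\|_\infty^2$ & vertices carrying the mass\\ \hline
$0<|\lambda|<\sqrt{d_*}$ & order $1$ & $O(1)$\\
$\sqrt{d_*}<|\lambda|<1$ & $n^{-1+\gamma(\lambda)+o(1)}$ & $n^{1-o(1)}$\\
$1<|\lambda|<\sqrt d$ & $n^{-1+o(1)}$ & $n^{1-o(1)}$
\end{tabular}
\end{center}

The exponent has a simple origin. A fraction $1-\theta$ of the vertices cannot be reached from any directed cycle. They span a subcritical digraph of mean degree $d_*$, whose longest path has about $\ln n/\ln(1/d_*)$ vertices. Going backwards along this path, \eqref{eq:eig} multiplies $\psi$ by $1/\lambda$ at each step. For $|\lambda|<1$, an entry of size $n^{-1/2}$ thus becomes one of size $n^{(-1+\gamma)/2}$. This one-sided amplification is reminiscent of the Hatano--Nelson model \cite{HN}. Theorem \ref{thm:deloc} says that nothing else in the graph concentrates an eigenvector more strongly.

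\begin{remark}
The unit circle has to be excluded from Theorem \ref{thm:deloc}. With probability bounded away from zero, $G$ contains a short cycle that no other arc enters, and such a cycle supports an eigenvector with $|\lambda|=1$. In Theorem \ref{thm:loc}, the eigenvector is unique up to a phase when the eigenvalue is simple. In general, the proof applies to any eigenvector selected using only the part of $G$ that can be reached from a cycle.
\end{remark}

\subsection{Motivation, background and related work.}

\subsubsection*{Eigenvalues of sparse digraphs.}
Coste \cite{Cos} bounded the second eigenvalue of the random walk on a digraph with prescribed bounded degrees, by an argument designed to need no information on the eigenvectors. He asked whether his bound is sharp, and recalled the conjectured limit of the spectrum in the regular case. A matching lower bound, under conditions on the degrees, is due to Bordenave and Zhu \cite{BZ}. The oriented Kesten--McKay law was proved by He and Huang \cite{HH}. For our model, Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that the empirical spectral measure converges, and Coste and Zhu \cite{CZ} studied the edge of the spectrum. With the eigenvalues now largely understood, the eigenvectors are the natural next question.

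\subsubsection*{Eigenvectors of undirected graphs.}
Eigenvectors of the undirected Erd\H{o}s--R\'enyi graph are delocalized when $d$ grows fast enough \cite{EKYY}. Alt, Ducatez and Knowles \cite{ADK1,ADK2} established coexisting delocalized and localized phases for degrees diverging at most logarithmically. For bounded degree, delocalization is known on random regular graphs \cite{HY}, whose local geometry is deterministic. For bounded mean degree, Arras and Bordenave \cite{AB} proved that the limiting tree has absolutely continuous spectrum when $d$ is large. We know of no analogue of Theorem \ref{thm:deloc} for the finite undirected graph.

\subsubsection*{Eigenvectors of non-Hermitian matrices.}
Delocalization was proved for dense matrices with independent entries by Rudelson and Vershynin \cite{RV}, and for Erd\H{o}s--R\'enyi digraphs of polynomially growing degree by He \cite{He}. Structural results for regular digraphs are in \cite{LLTTY}. In the physics literature, Metz and Neri \cite{MN} predicted localization transitions in weighted sparse digraphs, for eigenvectors at the boundary of the spectrum and for outliers. To our knowledge, the present paper gives the first delocalization bound of the form \eqref{eq:main} for Erd\H{o}s--R\'enyi digraphs with bounded $d$, and the first determination of their mobility edge.

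\subsubsection*{Methods.}
We use Girko's hermitization (see \cite{BC}) and the cavity equations of Rogers and P\'erez Castillo \cite{RP}. The use of Ward's identity and of an induction on the spectral scale is classical for local laws, see \cite{EKYY}. Section \ref{sec:fixed} is close in spirit to the analysis of matchings on trees in \cite{BLS}. The inequality behind Theorem \ref{thm:support} is a quantitative form of Vontobel's concavity of the Bethe entropy \cite{Von}.

\medskip
The following questions are not settled here.
\begin{enumerate}
\item What happens near the three circles of radii $\sqrt{d_*}$, $1$ and $\sqrt d$?
\item Are \emph{all} eigenvectors localized when $0<|\lambda|<\sqrt{d_*}$?
\item In the model of \cite{Cos}, all degrees are at least two and the amplifying paths are absent. Are all bulk eigenvectors completely delocalized?
\end{enumerate}

\subsection{Conventions and notations.}

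An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. Constants $C,c>0$ may depend on $d$, $\cK$ and the other fixed parameters. A \emph{path} is directed and has distinct vertices. For $W\subset[n]$, the principal submatrix of $A$ on $W$ is $A_W$. The digraph obtained by deleting a vertex set $\Gamma$ is $G-\Gamma$, and its quantities carry a superscript $(\Gamma)$. We write $r=|z|^2$, and $\sP\phi$ for the integral of $\phi$ against a law $\sP$. On $[0,\infty]$ we set $1/0=\infty$ and $1/\infty=0$; addition and inversion are then continuous. With high probability, all in- and out-degrees of $G$ are at most $\ln n$.

\section{Proof of the main theorem.}

\subsection{Outline.}

An eigenvector satisfies $|\psi(x)|^2\le\eta R_x$, where $R_x$ is a diagonal entry of a resolvent at scale $\eta$. We must therefore bound $R_x$ for $\eta$ close to $1/n$. The $R_x$ have companions $L_x$, which play the same role for left eigenvectors. The argument has three ingredients.

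First, the empirical laws of $R_x$ and $L_x$ almost solve a cavity equation, down to $\eta=n^{-1+\eps}$. Second, a counting identity rules out all degenerate solutions of this equation. Third, lower bounds on typical $L_x$ give upper bounds on \emph{every} $R_x$, up to an amplification along paths that receive few arcs from the bulk of the graph.

The main obstacle is that, when $\eta\to0$, the cavity equation becomes invariant under $(R,L)\mapsto(R/\Lambda,\Lambda L)$. It therefore cannot determine the size of $R$. We call $\Lambda$ the \emph{gauge}, and we fix it through the identity $\sum_xR_x=\sum_xL_x$. This works when these sums are not dominated by the amplifying paths, which is the condition $|z|^2>d_*$.

\subsection{Definitions: resolvents and the cavity map.}

For $z\in\mathbb C$ and $\eta>0$, set $Y=A-z$ and
\[
\bR=\eta(Y^*Y+\eta^2)^{-1},\qquad \bL=\eta(YY^*+\eta^2)^{-1},\qquad \bC=(Y^*Y+\eta^2)^{-1}Y^* .
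\]
Write $R_x=\bR_{xx}$ and $L_x=\bL_{xx}$. Transposing $A$ exchanges these two families. The \emph{energy} of a vector $f$ is
\[
\cE(f)=\eta\|f\|^2+\eta^{-1}\|Yf\|^2 .
\]
The following deterministic facts are checked in Appendix \ref{app}.

\begin{lem}\label{lem:alg}\leavevmode
\begin{enumerate}[(a)]
\item $R_x=\max\{|f(x)|^2:\cE(f)\le1\}$. The same holds for $L_x$, with $Y^*$ in place of $Y$.
\item $0<\bR,\bL\le1/\eta$ and $\sum_xR_x=\sum_xL_x$. Dividing $\eta$ by $s\ge1$ changes each $R_x$ by a factor in $[1/s,s]$.
\item $\sum_{y'}|\bR_{yy'}|^2+\sum_w|\bC_{yw}|^2=R_y/\eta$ and $\sum_{w'}|\bL_{ww'}|^2\le L_w/\eta$.
\item For $\Gamma\subset[n]$, $\ \sum_{y\notin\Gamma}\big(|R_y-R_y^{(\Gamma)}|+|L_y-L_y^{(\Gamma)}|\big)\le4|\Gamma|/\eta$.
\item Let $a=(A_{xy})_{y\neq x}$ and $b=(A_{wx})_{w\ne x}$, and put
\[
U=\eta+a^\top\bR^{(x)}a,\qquad V=\eta+b^\top\bL^{(x)}b,\qquad\zeta=A_{xx}-z-a^\top\bC^{(x)}b .
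\]
Then $(R_x,L_x,\bC_{xx})=(U,V,\bar\zeta)/(UV+|\zeta|^2)$.
\item For $\Gamma\subset[n]$ and any $f$, let $g(w)=\sum_{x\in\Gamma}A_{wx}f(x)$ for $w\notin\Gamma$. Then $\cE(f)\ge g^*\bL^{(\Gamma)}g$.
\end{enumerate}
\end{lem}

Let $\sP,\sQ$ be laws on $[0,\infty]$, and let $r>0$ and $\alpha_1,\alpha_2\in[0,\infty]$. Consider
\begin{equation}\label{eq:UV}
U=\alpha_1+\sum_{i=1}^Nu_i,\qquad V=\alpha_2+\sum_{j=1}^{N'}v_j,
\end{equation}
where $N,N'$ are Poisson$(d)$, $u_i\sim\sP$, $v_j\sim\sQ$, and all variables are independent. The \emph{cavity map} is
\[
T_{r,\alpha_1,\alpha_2}(\sP,\sQ)=\Big(\text{law of }\frac1{V+r/U},\ \text{law of }\frac1{U+r/V}\Big).
\]
Fix a metric $\dist$ for weak convergence on the compact space of pairs of laws. The map $T$ is jointly continuous in all its arguments, and uniformly so when $r$ stays in a compact subset of $(0,\infty)$.

For $\Lambda>0$, let $\sP^\Lambda$ and $\sQ^\Lambda$ be the empirical laws of $(R_x/\Lambda)_{x\in[n]}$ and $(\Lambda L_x)_{x\in[n]}$. Finally, put $\chi(u)=u/(1+u)$, and let $a_*\in(0,\theta)$ be the unique positive solution of $a=e^{-da}(1-e^{-da})$.

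\subsection{Proof of the main theorem.}

The three ingredients are the following propositions.

\begin{prop}\label{prop:cavity}
Fix $\eps,\delta>0$ and a compact $\cK\subset\mathbb C\setminus\{0\}$. There is $c>0$ such that, for large $n$, all $z\in\cK$ and all $\eta,\Lambda>0$ with $n\eta\min(\Lambda,\Lambda^{-1})\ge n^\eps$,
\[
\PP\Big(\dist\big((\sP^\Lambda,\sQ^\Lambda),\ T_{r,\eta/\Lambda,\eta\Lambda}(\sP^\Lambda,\sQ^\Lambda)\big)>\delta\Big)\le e^{-c\ln^2n}.
\]
\end{prop}

\begin{prop}\label{prop:stab}
Fix $\delta,C_1>0$ and a compact $I\subset(0,d)$. There are $M\ge1$ and $\delta'>0$ with the following property. If $r\in I$, $\min(\alpha_1,\alpha_2)\le\delta'$ and
\[
\dist\big((\sP,\sQ),T_{r,\alpha_1,\alpha_2}(\sP,\sQ)\big)\le\delta',\qquad a_*/4\le\sP\chi\le a_*/2,
\]
then $\sP(u>1/M)>\theta-\delta$, $\ \sQ(v>1/M)>\theta-\delta$ and $\max(\alpha_1,\alpha_2)<1/(C_1M)$.
\end{prop}

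\begin{prop}\label{prop:prop}
Let $\cK$ be as in Theorem \ref{thm:deloc} and let $\eps\in(0,1)$. There are $\delta\in(0,\theta)$ and $C_1>0$ with the following property. Consider any deterministic family of at most $n^3$ triples $(z,\eta,t)$ with $z\in\cK$, $t>C_1\eta$ and $n\eta t\ge n^\eps$. With high probability, for each triple such that
\begin{equation}\label{eq:hyp}
\#\{x:L_x>t\}\ge(\theta-\delta)n,
\end{equation}
we have
\begin{equation}\label{eq:concl}
\sum_{x\in X}R_x\le\frac{n^{\eps}}{t}\,n^{\gamma(z)}|X|^{1-\gamma(z)}\qquad\text{for all }X\subset[n].
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
Take $\eps=1/J$ with $J$ a large integer, and set $\eta_j=n^{-j\eps}$ for $0\le j\le J-5$. Let $\delta,C_1$ be given by Proposition \ref{prop:prop}. Then let $M,\delta'$ be given by Proposition \ref{prop:stab}, with $I=\{|z|^2:z\in\cK\}$.

Consider all $z$ in a $1/n$-net of $\cK$ of size $O(n^2)$, all $\eta_j$, and all powers of two $\Lambda$ with $\Lambda^{\pm1}\le2n^{2\eps}$. With high probability, the following hold for all these parameters:
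\begin{itemize}
\item the distance in Proposition \ref{prop:cavity} is at most $\delta'$;
\item Proposition \ref{prop:prop} applies to $A$ with $t=1/(M\Lambda)$, and to $A^\top$ with $t=\Lambda/M$, whenever $t>C_1\eta_j$;
\item all degrees are at most $\ln n$.
\end{itemize}
We work on this event and fix $z$ in the net.

Let $\Lambda_j$ be the smallest power of two $\Lambda$ for which $\sP^\Lambda\chi\le a_*/2$ at scale $\eta_j$. Since $\chi(2u)\le2\chi(u)$, we also have $\sP^{\Lambda_j}\chi\ge a_*/4$. We prove by induction that
\begin{equation}\label{eq:gauge}
n^{-\eps}\le\Lambda_j\le n^\eps .
\end{equation}
For $j=0$, Lemma \ref{lem:alg}(a,b) gives $c/\ln n\le R_x\le1$, which is enough.

Assume \eqref{eq:gauge} at step $j-1$, and write $\Lambda=\Lambda_j$ and $\eta=\eta_j$. Lemma \ref{lem:alg}(b) gives $\Lambda^{\pm1}\le2n^{2\eps}$. Moreover $\min(\eta/\Lambda,\eta\Lambda)\le\eta\le n^{-\eps}$. So Proposition \ref{prop:stab} applies. It shows that $\eta\Lambda^{\pm1}<1/(C_1M)$ and
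\[
\#\{x:R_x>\Lambda/M\}\ge(\theta-\delta)n,\qquad\#\{x:L_x>1/(M\Lambda)\}\ge(\theta-\delta)n .
\]
Combine these bounds with \eqref{eq:concl} for $X=[n]$, applied to $A$ and to $A^\top$. This gives
\[
cn\Lambda\le\sum_xR_x\le Mn^{1+\eps}\Lambda,\qquad\frac{cn}\Lambda\le\sum_xL_x\le\frac{Mn^{1+\eps}}\Lambda .
\]
The two sums are equal, so $\Lambda^{\pm2}\le Cn^\eps$. This proves \eqref{eq:gauge} at step $j$.

Now let $A\psi=\lambda\psi$ with $\|\psi\|=1$ and $\lambda\in\cK$. Choose $z$ in the net with $|z-\lambda|\le1/n$, and take $\eta=\eta_{J-5}=n^{-1+5\eps}$. Then $\cE(\psi)\le2\eta$. By Lemma \ref{lem:alg}(a), \eqref{eq:concl} and \eqref{eq:gauge},
\[
\sum_{x\in X}|\psi(x)|^2\le2\eta\sum_{x\in X}R_x\le2Mn^{7\eps}\Big(\frac{|X|}n\Big)^{1-\gamma(z)} .
\]
Since $|\gamma(z)-\gamma(\lambda)|\le C/n$ and $\eps$ is arbitrarily small, the theorem follows.
\end{proof}

\subsection{Organisation of the rest of the paper.}

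Propositions \ref{prop:cavity}, \ref{prop:stab} and \ref{prop:prop} are proved in Sections \ref{sec:cavity}, \ref{sec:fixed} and \ref{sec:prop}. Section \ref{sec:loc}, which is independent of them, proves Theorem \ref{thm:loc}. Section \ref{sec:support} proves Theorem \ref{thm:support}; it is the only place where \cite{SSS} is used.

\section{Proof of Proposition \ref{prop:cavity}.}\label{sec:cavity}

Write $T=(T^1,T^2)$ for $T_{r,\eta/\Lambda,\eta\Lambda}$. By compactness, it suffices to compare the two pairs of laws on finitely many continuous test functions. By transposition, it suffices to treat the first coordinate. So fix a continuous function $\phi$ on $[0,\infty]$.

Let $k=\lceil\ln^2n\rceil$. For $n-k\le m\le n$, let $(\sP_m,\sQ_m)$ be the empirical laws in gauge $\Lambda$ for the matrix $A_{[m]}$. By Lemma \ref{lem:alg}(d) and the assumption on $\eta$ and $\Lambda$,
\begin{equation}\label{eq:close}
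\dist\big((\sP_m,\sQ_m),(\sP_n,\sQ_n)\big)=o(1),
\end{equation}
deterministically and uniformly in all parameters. Put $X_m=\phi(R_m/\Lambda)$, where $R_m$ is computed for $A_{[m]}$. We evaluate the average $\bar X=k^{-1}\sum_{m=n-k+1}^nX_m$ in two ways.

\subsection{Adding vertices.}

Condition on $A_{[m-1]}$. Up to an event of probability $o(1)$, the vertex $m$ has no loop, and its out-neighbours $y_i$ and in-neighbours $w_j$ are two independent Poisson$(d)$ samples of uniform points of $[m-1]$. With all resolvents on the right-hand sides computed for $A_{[m-1]}$, set
\[
U_0=\Lambda^{-1}\Big(\eta+\sum_iR_{y_i}\Big),\qquad V_0=\Lambda\Big(\eta+\sum_jL_{w_j}\Big).
\]
Let $i\ne i'$ and $j\neq j'$. By Lemma \ref{lem:alg}(c), given $y_i$, the conditional means of $|\bR_{y_iy_{i'}}/\Lambda|^2$ and $|\bC_{y_iw_j}|^2$ are at most $2n^{-\eps}R_{y_i}/\Lambda$. Given $w_j$, that of $|\Lambda\bL_{w_jw_{j'}}|^2$ is at most $2n^{-\eps}\Lambda L_{w_j}$. By Markov's inequality, the quantities of Lemma \ref{lem:alg}(e) satisfy, with conditional probability $1-o(1)$,
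\[
|U/\Lambda-U_0|\le n^{-\eps/4}\sqrt{U_0},\qquad|\Lambda V-V_0|\le n^{-\eps/4}\sqrt{V_0},\qquad|\zeta+z|\le n^{-\eps/4}\sqrt{U_0}.
\]
These bounds imply that $\Lambda V$ is close to $V_0$ in the compact space $[0,\infty]$. They also imply that $\Lambda|\zeta|^2/U$ is close to $r/U_0$. Indeed, if $U_0$ stays bounded, then $\zeta+z\to0$ and $U/\Lambda-U_0\to0$; if $U_0\to\infty$, both quantities tend to $0$. Since $R_m/\Lambda=1/(\Lambda V+\Lambda|\zeta|^2/U)$, we obtain
\[
\EE[X_m\mid A_{[m-1]}]=T^1(\sP_{m-1},\sQ_{m-1})\phi+o(1)
\]
uniformly. By Azuma's inequality and \eqref{eq:close}, $|\bar X-T^1(\sP_n,\sQ_n)\phi|\le\delta$ outside an event of probability $2e^{-ck}$.

\subsection{Removing vertices.}

Relabel the vertices by an independent uniform permutation, which does not change the law of $A$. Condition on the original matrix, and reveal the vertices that receive the labels $n,n-1,\dots$ one after another. The vertex labelled $m$ is uniform among the $m$ remaining ones, so the conditional mean of $X_m$ is $\sP_m\phi$. By Azuma's inequality and \eqref{eq:close}, $|\bar X-\sP_n\phi|\le\delta$ outside an event of probability $2e^{-ck}$.

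Comparing the two evaluations of $\bar X$ proves the proposition. \qed

\section{Fixed points of the cavity map.}\label{sec:fixed}

In this section $(\sP,\sQ)$ is a fixed point of $T_{r,\alpha_1,\alpha_2}$. The variables $u\sim\sP$ and $v\sim\sQ$ are independent, and $U,V$ are as in \eqref{eq:UV}. We use Mecke's formula in the following form: the expected sum of a function of one term of \eqref{eq:UV} and of the other terms equals $d$ times its expectation when that term is an extra independent sample.

\subsection{A counting identity.}

The masses at $0$ and $\infty$ are governed by the system
\begin{equation}\label{eq:pair}
a=e^{-db}(1-e^{-da}),\qquad b=e^{-da}(1-e^{-db}).
\end{equation}
If $a>0=b$, then $a=\theta$. If $a,b>0$, then $(e^{da}-1)/a=e^{da+db}=(e^{db}-1)/b$, so $a=b=a_*$. In that case $e^{2da}=(e^{da}-1)/a>d$, and therefore
\begin{equation}\label{eq:imb}
(1-e^{-da_*})^2=a_*^2e^{2da_*}>da_*^2 .
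\end{equation}

\begin{lem}\label{lem:balance}
Suppose that $\alpha_1=0$, and that $u$ is almost surely finite and not identically zero. Then $\alpha_2=0$, $v$ is almost surely finite, and $\PP(u>0)=\theta$. The same holds with $(u,\alpha_1)$ and $(v,\alpha_2)$ exchanged.
\end{lem}

\begin{proof}
We have $\alpha_2<\infty$, since otherwise $u=0$. Let $a=\PP(u>0)$ and $b=\PP(v=\infty)$. The variable $1/(V+r/U)$ is positive if and only if $V<\infty$ and $U>0$. The variable $1/(U+r/V)$ is infinite if and only if $U=0$ and $V=\infty$. Hence $(a,b)$ solves \eqref{eq:pair}.

Let $\xi=u/(u+1/v)$, with $\xi=0$ when $u=0$, and let $\Sigma=\EE\big[\frac{UV}{r+UV};V<\infty\big]$. Since $1/v$ has the law of $U+r/V$, Mecke's formula gives
\[
d\,\EE\xi=\EE\Big[\frac U{U+r/V};U>0\Big]=\Sigma+(1-e^{-da})(1-e^{-db}).
\]
On the other hand, $d\,\EE[\xi;v=\infty]=dab$. When $v<\infty$ we have $\xi=v/(v+1/u)$, and $1/u$ has the law of $V+r/U$. Mecke's formula now gives
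\[
d\,\EE[\xi;v<\infty]=\EE\Big[\frac{V-\alpha_2}{V+r/U};V<\infty\Big]=\Sigma-\EE[\alpha_2u].
\]
Comparing the two computations,
\[
(1-e^{-da})(1-e^{-db})-dab+\EE[\alpha_2u]=0 .
\]
By \eqref{eq:imb}, this excludes $b>0$. So $b=0$, $a=\theta$ and $\alpha_2=0$.
\end{proof}

\subsection{Classification.}

\begin{lem}\label{lem:class}
Let $0<r<d$ and $\min(\alpha_1,\alpha_2)=0$. Suppose that $u$ is not identically zero and that $\PP(u=\infty)<a_*$. Then $\alpha_1=\alpha_2=0$, both $u$ and $v$ are almost surely finite, and $\PP(u>0)=\PP(v>0)=\theta$.
\end{lem}

\begin{proof}
We first show that $V$ is not identically zero. If it were, $u$ would have the law of $U/r$. Then $\alpha_1<\infty$, and $a=\PP(u=\infty)$ solves $a=1-e^{-da}$. As $a<\theta$, this forces $a=0$. The function $\Phi(s)=1-\EE e^{-su}$ is then increasing, concave and positive for $s>0$, and it tends to $0$ at $0$. Hence
\[
\Phi(s)\ge1-e^{-d\Phi(s/r)}\ge1-e^{-d\Phi(s)/\max(1,r)} .
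\]
This is impossible for small $s$, because $d>\max(1,r)$.

Suppose that $\alpha_1>0$. Then $\alpha_2=0$ and $v\le1/\alpha_1$, and $v$ is not identically zero by the first paragraph. Lemma \ref{lem:balance} gives $\alpha_1=0$, a contradiction. So $\alpha_1=0$.

Next, $u$ is finite. If $\alpha_2>0$, this follows from $u\le1/\alpha_2$. If $\alpha_2=0$, the pair $(\PP(u=\infty),\PP(v>0))$ solves \eqref{eq:pair}, so its first coordinate lies in $\{0,a_*,\theta\}$ and must be $0$.

Lemma \ref{lem:balance} now shows that $\alpha_2=0$, that $v$ is finite and that $\PP(u>0)=\theta$. By the first paragraph $v$ is not identically zero, and the same lemma gives $\PP(v>0)=\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $\mathcal F$ be the compact set of tuples $(r,\alpha_1,\alpha_2,\sP,\sQ)$ that satisfy the hypotheses with $\delta'=0$. Lemma \ref{lem:class} applies to each of them. The sets
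\[
O_M=\{\sP(u>1/M)>\theta-\delta,\ \sQ(v>1/M)>\theta-\delta\}
\]
are open, increase with $M$, and cover $\mathcal F$. So $\mathcal F\subset O_M$ for some $M$. Then $O_M\cap\{\max(\alpha_1,\alpha_2)<1/(C_1M)\}$ is a neighbourhood of $\mathcal F$. By compactness and the continuity of $T$, it contains every tuple satisfying the hypotheses when $\delta'$ is small enough.
\end{proof}

\section{Proof of Proposition \ref{prop:prop}.}\label{sec:prop}

Given $(z,\eta,t)$, let $S=\{x:R_x>4/t\}$. We show that small trees in $S$ receive few arcs from the bulk of the graph. This is a property of $G$ alone, which is what makes the bound uniform in $z$.

Set $\eps_1=\eps/3$ and
\[
m_0=\Big\lceil\frac{3\ln n}{\ln(1/d_*)}\Big\rceil,\qquad j_0=\lceil\sqrt{\ln n}\,\rceil .
\]
We will choose a small $\sigma>0$, then a small $\delta>0$, then a large integer $k_0$, and then $C_1$.

\subsection{Deep vertices and thin sets.}

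The \emph{ancestors} of $w$ are the vertices from which $w$ can be reached, including $w$ itself. Call $w$ \emph{shallow} if it has at most $k_0$ ancestors and they span no directed cycle. Otherwise call it \emph{deep}. Let $\cI(G')$ be the set of deep vertices of a digraph $G'$.

If $w$ is shallow with ancestor set $W$, then no arc enters $W$, so $(Y^*g)|_W=(A_W-z)^*g|_W$ for every $g$. Since $A_W$ is nilpotent and has size at most $k_0$, the inverse of $A_W-z$ is bounded on $\cK$. By Lemma \ref{lem:alg}(a), there is $C_1=C_1(k_0,\cK)$ such that, in any digraph,
\begin{equation}\label{eq:shallow}
L_w\le C_1\eta/2\qquad\text{for every shallow }w.
\end{equation}

By local convergence, $|\cI(G)|/n$ converges in probability to the probability that a Poisson$(d)$ tree has more than $k_0$ vertices. We choose $k_0$ so that this limit is at most $\theta+\delta$. Deleting a set $\Gamma$ can only change the status of vertices reachable from $\Gamma$ in at most $k_0$ steps. Hence the following event has high probability: all degrees are at most $\ln n$, and
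\begin{equation}\label{eq:regular}
(\theta-2\delta)n\le|\cI(G-\Gamma)|\le(\theta+2\delta)n
\end{equation}
for every $\Gamma$ with $|\Gamma|\le m_0$. We call this event $\Omega$.

A set $\Gamma$ is \emph{thin} if at most $\sigma\ln n$ arcs go from $\cI(G-\Gamma)$ to $\Gamma$. An \emph{arborescence} is a subgraph of $G$ that is a rooted tree with all arcs pointing away from the root. It is \emph{narrow} if it has at most $m_0$ vertices and at most $j_0$ leaves, and thin if its vertex set is thin.

A rooted tree is built by attaching one path for each leaf. So a narrow arborescence with $m$ vertices has at most $(m+1)^{2j_0}=n^{o(1)}$ possible shapes, and
\begin{equation}\label{eq:count}
\EE\,\#\{\text{narrow arborescences with $m$ vertices}\}\le n^{1+o(1)}d^m .
\end{equation}

\begin{lem}\label{lem:thin}
If $\sigma$ and $\delta$ are small enough, the following holds with high probability.
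\begin{enumerate}[(a)]
\item For each $m\le m_0$, there are at most $n^{1+2\eps_1}d_*^m$ thin narrow arborescences with $m$ vertices. In particular, none has $m_0$ vertices.
\item No thin narrow arborescence has two further arcs of $G$ between its vertices.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\Gamma$ with $m\le m_0$ vertices. Condition on $A_\Gamma$ and on a digraph $G-\Gamma$ satisfying \eqref{eq:regular}. The number $N$ of arcs from $\cI(G-\Gamma)$ to $\Gamma$ is binomial, with mean at least $dm(\theta-2\delta)$. Since $e^{-d\theta}=1-\theta$,
\[
\PP(N\le\sigma\ln n)\le\sigma^{-\sigma\ln n}\,\EE\sigma^N\le n^{\sigma\ln(1/\sigma)}e^{-dm(\theta-2\delta)(1-\sigma)}\le n^{\eps_1}(1-\theta)^m
\]
when $\sigma$ and $\delta$ are small. By \eqref{eq:count}, the expected number on $\Omega$ of the objects in (a) is at most $n^{1+\eps_1+o(1)}d_*^m$. Two further arcs multiply this by at most $(m^2p)^2=n^{-2+o(1)}$. Markov's inequality and a union bound over $m$ conclude.
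\end{proof}

\subsection{Trees with large resolvent entries are thin.}

We need the fact that a few random vectors from a large, well-spread family are nearly orthogonal, with a bounded number of exceptions.

\begin{lem}\label{lem:orth}
Let $(\xi_w)_{w\in W}$ be vectors with $\sum_w\xi_w\xi_w^*\le s\,\mathrm{Id}$, and let $w_1,\dots,w_N$ be independent and uniform in $W$. Call an index $i$ \emph{heavy} if $\|\xi_{w_i}\|\ge1$. Call it \emph{exceptional} if it is heavy and $\xi_{w_i}$ is at distance less than $1/\sqrt2$ from the span of $\{\xi_{w_j}:j\neq i\}$. Then, for every integer $K\ge1$,
\[
\PP(\text{at least $2K$ indices are exceptional})\le2^N\big(64N^5s/|W|\big)^K .
\]
\end{lem}

\begin{proof}
For heavy $i$, let $e_i=\xi_{w_i}/\|\xi_{w_i}\|$. For $D\subset[N]$, let $\Pi_D$ be the orthogonal projection onto the span of $\{\xi_{w_j}:j\in D\}$. Start with $D$ equal to the set of indices that are not heavy. As long as there are distinct $i,j\notin D$ with $\|\Pi_{D\cup\{j\}}e_i\|>1/(8N)$, add both to $D$.

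Suppose that at least two indices remain outside $D$ at the end. The Gram matrix of the vectors $(1-\Pi_D)e_i$, $i\notin D$, has diagonal entries at least $63/64$ and off-diagonal entries of modulus at most $1/(8N)$. Its smallest eigenvalue is thus at least $1/2$, and no remaining index is exceptional. So if there are $2K$ exceptional indices, the procedure runs for at least $K$ rounds.

There are at most $2^NN^{2K}$ choices for the initial set and the first $K$ pairs $(i,j)$. Fix one. Reveal the points of the initial set, then $w_j$ and $w_i$ for each pair in turn. A projection $\Pi$ of rank at most $N$ satisfies $\sum_w\|\Pi\xi_w\|^2\le Ns$. Each round requires $\|\Pi_{D\cup\{j\}}\xi_{w_i}\|>1/(8N)$, which therefore has conditional probability at most $64N^3s/|W|$.
\end{proof}

\begin{lem}\label{lem:Sthin}
If $\delta$ is small enough in terms of $\sigma$, the following holds with high probability. For every triple of the family that satisfies \eqref{eq:hyp}, every narrow arborescence with all its vertices in $S$ is thin.
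\end{lem}

\begin{proof}
By \eqref{eq:count}, the expected number of narrow arborescences is at most $n^{C_2}$, where $C_2$ depends only on $d$. Fix a triple and a set $\Gamma$ with $|\Gamma|\le m_0$. Let
\[
\cI=\cI(G-\Gamma),\qquad\cL=\{w\notin\Gamma:L_w^{(\Gamma)}\ge t/2\}.
\]
By \eqref{eq:shallow} and $t>C_1\eta$, we have $\cL\subset\cI$. By Lemma \ref{lem:alg}(d), at most $8m_0/(\eta t)=o(n)$ vertices have $|L_w-L^{(\Gamma)}_w|\ge t/2$. So $\Omega$ and \eqref{eq:hyp} together imply $|\cI\setminus\cL|\le4\delta n$, and this inequality depends only on $G-\Gamma$.

Condition on $A_\Gamma$ and on any $G-\Gamma$ with $|\cI\setminus\cL|\le4\delta n$. By a union bound over triples and arborescences, it suffices to show that the conditional probability that $\Gamma\subset S$ and $\Gamma$ is not thin is $O(n^{-C_2-4})$.

The number of arcs from $\cI\setminus\cL$ to $\Gamma$ is binomial with mean at most $4\delta dm_0$. If $\delta$ is small, it exceeds $\frac\sigma2\ln n$ with probability at most $n^{-C_2-4}$.

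We turn to the arcs from $\cL$. Generate all arcs entering $\Gamma$ by placing a Poisson number of marks, of mean $-\ln(1-p)$, on each pair $(w,x)\in\Gamma^c\times\Gamma$; the arc is present when the pair has a mark. The total number $N$ of marks is at most $C\ln n$, except with probability $n^{-C_2-4}$. Given $N$, the starting points $w_1,\dots,w_N$ of the marks are independent and uniform in $\Gamma^c$.

Apply Lemma \ref{lem:orth} to the columns $\xi_w$ of the matrix $(2\bL^{(\Gamma)}/t)^{1/2}$, with $s=2/(\eta t)\le2n^{1-\eps}$. For a large constant $K$, fewer than $2K$ marks are exceptional, except with probability $n^{-C_2-4}$. The heavy marks are those with $w_i\in\cL$.

Suppose that a heavy mark $(w_i,x)$ is not exceptional. Then $w_i$ differs from all the other $w_j$. The vector $g$ of Lemma \ref{lem:alg}(f) equals $f(x)$ at $w_i$, and is otherwise supported on the other $w_j$. Therefore, for every $f$,
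\[
\cE(f)\ge\frac t2\Big\|\sum_wg(w)\xi_w\Big\|^2\ge\frac t4|f(x)|^2 ,
\]
which means that $x\notin S$. So if $\Gamma\subset S$, every heavy mark is exceptional. Then at most $2K+\frac\sigma2\ln n$ arcs go from $\cI$ to $\Gamma$, and $\Gamma$ is thin.
\end{proof}

\subsection{Solving the equation inside $S$.}

The rest of the argument is deterministic. Assume $\Omega$ and the conclusions of Lemmas \ref{lem:thin} and \ref{lem:Sthin}, and fix a triple satisfying \eqref{eq:hyp}. Deleting a leaf never increases the number of leaves. So Lemma \ref{lem:thin}(a) implies:
\begin{equation}\label{eq:star}
\text{an arborescence in $S$ with at most $j_0$ leaves has fewer than $m_0$ vertices, and is thin.}
\end{equation}
For $x\in S$, let $h(x)$ be the largest number of vertices of a path in $S$ starting at $x$. Put $h(x)=0$ for $x\notin S$. By \eqref{eq:star} and Lemma \ref{lem:thin}(a), $h(x)<m_0$ and
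\begin{equation}\label{eq:hcount}
\#\{x:h(x)=\ell\}\le n^{1+2\eps_1}d_*^\ell\qquad(0\le\ell<m_0).
\end{equation}

Fix $x\in S$. Let $\cC$ be the set of vertices reachable from $x$ by a path in $S$, and let $\mathcal T$ be a spanning arborescence of $\cC$ rooted at $x$.

\subsubsection*{The set $\cC$ is small.}
Let $D=\lceil m_0/j_0\rceil=O(\sqrt{\ln n})$. Let $\mathcal T'$ be the subtree of the vertices of $\mathcal T$ that have a descendant $D$ generations below. If $\mathcal T'$ had $j_0$ or more leaves, extending $j_0$ of them by $D$ steps would contradict \eqref{eq:star}. So $\mathcal T'$ has fewer than $j_0$ leaves, hence fewer than $m_0$ vertices. Every vertex of $\mathcal T$ lies at most $D$ generations below a vertex of $\mathcal T'\cup\{x\}$. Thus $|\cC|\le m_0(D+1)(\ln n)^D=n^{o(1)}$.

\subsubsection*{At most one arc inside $\cC$ is not in $\mathcal T$.}
If there were two, the paths of $\mathcal T$ from $x$ to their endpoints would form an arborescence with at most four leaves. This contradicts \eqref{eq:star} and Lemma \ref{lem:thin}(b).

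\subsubsection*{The inverse of $z-A_\cC$.}
For large $|z|$, the entry $(z-A_\cC)^{-1}_{xy}$ is the sum of $z^{-\ell}$ over all walks from $x$ to $y$ in $\cC$, where $\ell-1$ is the number of steps. If $\cC$ has no directed cycle, there are at most two such walks, and both are paths. Otherwise $\cC$ has exactly one directed cycle, of length $k$ say. The sum is then the term of the path of $\mathcal T$, multiplied by $(1-z^{-k})^{-1}$ if this path meets the cycle. These identities between rational functions remain valid on $\cK$, where $|1-z^{-k}|\ge c$ because $|z|$ stays away from $1$. With $q=\max(1,|z|^{-2})$, we get
\[
|(z-A_\cC)^{-1}_{xy}|\le Cq^{h(x)/2}\qquad(y\in\cC).
\]

\subsubsection*{Conclusion.}
Let $\cE(f)\le1$. For $y\in\cC$,
\[
\big((z-A_\cC)f|_\cC\big)(y)=\sum_{y'\notin\cC}A_{yy'}f(y')-(Yf)(y).
\]
The vertices $y'$ that contribute are outside $S$, so $|f(y')|\le2t^{-1/2}$. Also $|(Yf)(y)|\le\eta^{1/2}\le t^{-1/2}$, because \eqref{eq:hyp} forces $t<1/\eta$. Inverting $z-A_\cC$ and maximizing over $f$ gives
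\[
R_x\le n^{o(1)}q^{h(x)}/t .
\]
This bound is trivially true for $x\notin S$. Finally, $\gamma=\gamma(z)$ lies in $[0,1]$ and satisfies $qd_*^\gamma=1$. So \eqref{eq:hcount} yields
\[
\sum_{x\in X}q^{h(x)}\le\sum_{\ell<m_0}q^\ell\,|X|^{1-\gamma}\big(n^{1+2\eps_1}d_*^\ell\big)^\gamma\le m_0\,n^{2\eps_1}n^\gamma|X|^{1-\gamma}.
\]
This proves \eqref{eq:concl}. \qed

\section{Proof of Theorem \ref{thm:loc}.}\label{sec:loc}

\subsection{The acyclic part of the graph.}

Let $W$ be the set of vertices reachable from a directed cycle, and let $B=[n]\setminus W$. By Karp's theorem \cite{Kar}, with high probability $G$ has a nontrivial strongly connected component from which $(\theta+o(1))n$ vertices can be reached. Also $W\subset\cI(G)$ for every $k_0$. Therefore $|W|/n\to\theta$ and $\beta:=|B|p\to d_*$ in probability. We condition on $B$ and $A_W$, and assume that $\beta=d_*+o(1)$.

The set $B$ is characterized by three conditions: no arc goes from $W$ to $B$; the digraph $A_B$ is acyclic; every vertex of $W$ is reachable from a cycle inside $W$. Let $\PP_0$ be the law under which all arcs starting in $B$ are independent Bernoulli$(p)$. The conditional law of these arcs is then $\PP_0$ conditioned on $A_B$ being acyclic. By Harris's inequality, this event has $\PP_0$-probability at least $\exp(-2\sum_k\beta^k/k)\ge c$. It is therefore enough to show that the bad events have small probability under $\PP_0$.

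The nonzero eigenvalues of $A$ are those of $A_W$. Fix one of them, $z\in\cK$, and a unit eigenvector $\varphi$ of $A_W$ for it. A \emph{feeding path} of length $\ell\ge0$ is a path $\pp=(x_1,\dots,x_\ell,w)$ with all $x_i\in B$ and $w\in W$. Its weight is $c(\pp)=z^{-\ell}\varphi(w)$. Define
\[
\psi(x)=\sum_{\pp\text{ starting at }x}c(\pp)\qquad(x\in[n]).
\]
When $A_B$ is acyclic, $\psi$ is the eigenvector of $A$ that extends $\varphi$. Put
\[
q=|z|^{-2}>1,\qquad\kappa=\frac{\ln(1/\beta)}{\ln q}=\frac1{\gamma(z)}+o(1),\qquad\tau_*=\Big(\sum_w|\varphi(w)|^{2\kappa}\Big)^{1/\kappa}.
\]
All estimates below are uniform in $z\in\cK$ and in $\varphi$.

\subsection{A large entry.}

Let $Z_\ell$ be the set of $y\in B$ with the following property: for some $x\in B$, there is exactly one path from $x$ to $y$ in $B$, and it has $\ell$ vertices.

\begin{lem}\label{lem:paths}
Fix $K\ge1$. With $\PP_0$-probability at least $1-C/K-o(1)$, we have $|Z_\ell|\ge cn\beta^\ell$ for all $\ell\ge1$ such that $n\beta^\ell\ge K$. The constants $c,C$ do not depend on $K$.
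\end{lem}

\begin{proof}
Here $\ell=O(\ln n)$, and we consider paths in $B$ with $\ell$ vertices. Their expected number is of order $n\beta^\ell$. Given that one such path is present, the expected number of such paths meeting it is at most $C$. Indeed, a path sharing $j$ vertices with it, in $s$ maximal segments, contributes at most $\beta^{\ell-j}p^{s-1}$ for each placement of the segments. There are at most $(\ell-j+1)^2$ placements if $s=1$, and at most $\ell^{3s}$ in general.

Let $Z'_\ell$ be the set of endpoints of these paths. The second moment method, applied to each endpoint, gives $\EE_0|Z'_\ell|\ge cn\beta^\ell$. By the van den Berg--Kesten inequality, the variance of $|Z'_\ell|$ is at most the expected number of intersecting pairs of paths, hence at most $Cn\beta^\ell$. So $|Z_\ell'|\ge\frac12\EE_0|Z'_\ell|$ except with probability $C/(n\beta^\ell)$. These probabilities sum to at most $C/K$.

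If a path is not the only one between its ends, two of its vertices are joined by a path using none of its arcs. This has conditional probability at most $\ell^2p\sum_k\beta^k=O(\ln^2n/n)$. So with high probability $|Z'_\ell\setminus Z_\ell|\le\sqrt n\,\beta^\ell$ for all the relevant $\ell$.
\end{proof}

We will use Kleitman's theorem \cite{Kle}, in the form given in \cite[Chapter 4]{Bol}: given $k$ vectors of norm at least $2a$ in a normed space, at most $\binom k{\lfloor k/2\rfloor}$ of their $2^k$ subset sums lie in any open ball of radius $a$.

\begin{lem}\label{lem:lower}
For every $\delta>0$ there is $\eps>0$ such that $\PP_0(\|\psi\|_\infty^2<\eps\tau_*)\le\delta$ for large $n$.
\end{lem}

\begin{proof}
We may assume that $\|\varphi\|_\infty^2<\eps\tau_*$. When $\varphi(w)\neq0$, let $\ell(w)\ge1$ be the least integer with $q^{\ell(w)}|\varphi(w)|^2\ge4\eps\tau_*$. Since $\beta=q^{-\kappa}$, we have $\sum_w\beta^{\ell(w)}\ge\beta(4\eps)^{-\kappa}$. Discard the vertices $w$ with $n\beta^{\ell(w)}<K$. The remaining sum $\Sigma$ is at least $\beta(4\eps)^{-\kappa}-K$.

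Condition on a matrix $A_B$ that satisfies Lemma \ref{lem:paths}. Then $\psi$ is an affine function of the variables $A_{yw}$, for $y\in B$ and $w\in W$. If $y\in Z_{\ell(w)}$, the coefficient vector of $A_{yw}$ has sup norm at least $2\sqrt{\eps\tau_*}$. There are at least $cn\Sigma$ such pairs $(y,w)$.

Write each of these $A_{yw}$ as a product of independent Bernoulli variables with parameters $2p$ and $1/2$. The number $k$ of first factors equal to $1$ is binomial, with mean at least $c\Sigma$. Condition on everything except the $k$ corresponding second factors. By Kleitman's theorem, $\|\psi\|_\infty<\sqrt{\eps\tau_*}$ has conditional probability at most $2^{-k}\binom k{\lfloor k/2\rfloor}$. It remains to choose $K$ large, and then $\eps$ small.
\end{proof}

\subsection{The mass outside the large entries.}

\begin{lem}\label{lem:upper}
For every $\tau\in(0,\infty]$ there is a random set $X\subset[n]$ with
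\begin{align*}
\EE_0|X|&\le C+\sum_w\sum_{\ell\ge0}\beta^\ell\,\one\{q^\ell|\varphi(w)|^2>\tau\},\\
\EE_0\sum_{x\notin X}|\psi(x)|^2&\le C\sum_w\sum_{\ell\ge0}(\beta q)^\ell|\varphi(w)|^2\,\one\{q^\ell|\varphi(w)|^2\le\tau\}.
\end{align*}
\end{lem}

\begin{proof}
Put $x$ in $X$ if some feeding path from $x$ has $|c(\pp)|^2>\tau$, or if two feeding paths from $x$ separate and then meet again. The expected number of feeding paths of length $\ell$ ending at $w$ is at most $\beta^\ell$. A vertex of the second kind starts a stem of $j$ vertices, followed by two branches with $a$ and $b$ interior vertices and a common end. The expected number of such configurations is at most $d\sum_{j,a,b}\beta^{j+a+b}\le C$. This proves the first bound.

Let $s_\ell$ and $e_\ell$ be the sums of $q^{\ell/2}|\varphi(w)|$ and of $q^\ell|\varphi(w)|^2$ over the $w$ with $q^\ell|\varphi(w)|^2\le\tau$. Then $s_\ell^2\le ne_\ell$. Expand $|\psi(x)|^2$ for $x\notin X$. The diagonal terms contribute at most $\sum_\ell\beta^\ell e_\ell$ to the expectation. Two distinct paths share $j\ge1$ vertices and are disjoint afterwards. So, by the Cauchy--Schwarz inequality, the other terms contribute at most
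\[
p\sum_{j\ge1}\beta^j\Big(\sum_{a\ge0}\beta^as_{j+a}\Big)^2\le Cp\sum_{j,a}\beta^{j+3a/2}s_{j+a}^2\le C\sum_\ell\beta^\ell e_\ell .\qedhere
\]
\end{proof}

\subsection{End of the proof.}

In case (i), $\kappa\le1-c$ and $\beta q\ge1+c$. Take $\tau=s\tau_*$ with $0<s\le1$. Summing the geometric series in Lemma \ref{lem:upper} gives
\[
\EE_0|X|\le Cs^{-\kappa},\qquad\EE_0\sum_{x\notin X}|\psi(x)|^2\le Cs^{1-\kappa}\tau_* .
\]
Given $\delta'>0$, take $\eps$ from Lemma \ref{lem:lower}, so that $\|\psi\|^2\ge\eps\tau_*$ with probability at least $1-\delta'$. Then choose $s$ small and $k$ large. With $\PP_0$-probability at least $1-2\delta'$, we have $|X|\le k$, and $X$ carries a fraction at least $1-\delta$ of $\|\psi\|^2$.

In case (ii), $\kappa>1$ and $\beta q\le1-c$. Take $\tau=\infty$. Then $|X|$ and $\sum_{x\notin X}|\psi(x)|^2$ have bounded expectations. H\"older's inequality gives $\tau_*\ge n^{-1+1/\kappa}$. Now use Lemma \ref{lem:lower} and the bound
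\[
\|\psi\|^2\le|X|\,\|\psi\|_\infty^2+\sum_{x\notin X}|\psi(x)|^2 .
\]
With $\PP_0$-probability $1-o(1)$, we get $\|\psi\|_\infty^2/\|\psi\|^2\ge n^{-1+\gamma(z)-\delta}$.

In both cases, sum the failure probabilities over the at most $n$ eigenvalues of $A_W$ in $\cK$, and apply Markov's inequality. \qed

\section{Proof of Theorem \ref{thm:support}.}\label{sec:support}

\subsection{The limiting measure.}

Let $\nu_z$ be the limit of the empirical singular value distribution of $A-z$. We use the main result of \cite{SSS}, in the form given by its proof through hermitization. The empirical spectral measure of $A$ converges weakly in probability to a deterministic law $\mu_d$, and
\begin{equation}\label{eq:SSS}
\int\ln|z-\lambda|\,\mu_d(\mathrm d\lambda)=\int\ln s\,\nu_z(\mathrm ds)\qquad\text{for almost every }z.
\end{equation}
It suffices to show that $\mu_d$ charges the open annulus $r_1<|z|^2<r_2$.

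Fix $\eta>0$ and $r<r'$ in $(0,d)$. Quantities attached to $r'$ carry a prime. The matrix $H$ of Appendix \ref{app} is the weighted adjacency matrix of a graph converging locally to a Galton--Watson tree. Its resolvent therefore converges locally to that of the tree \cite{BL,BLS}. On the tree, Lemma \ref{lem:alg}(e) holds with $\zeta=-z$ and with no off-diagonal terms. This gives a random pair $(u,u')$ in $(0,1/\eta]^2$ such that
\begin{equation}\label{eq:joint}
(u,u')\overset{\text{law}}=\Big(\frac1{V+r/U},\frac1{V'+r'/U'}\Big),\qquad(U,U')=(\eta,\eta)+\sum_{i=1}^N(u_i,u_i').
\end{equation}
Here $N$ is Poisson$(d)$, the $(u_i,u_i')$ are independent copies of $(u,u')$, and $(V,V')$ is an independent copy of $(U,U')$.

The function $F_\eta=\int\ln(\eta^2+s^2)\,\nu_z(\mathrm ds)$ depends only on $r=|z|^2$. Since $\partial_z\ln\det(Y^*Y+\eta^2)=-\operatorname{tr}\bC$, Lemma \ref{lem:alg}(e) gives
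\begin{equation}\label{eq:der}
r\,\partial_rF_\eta=\EE\,\frac r{r+UV}.
\end{equation}

\subsection{A convexity inequality.}

Put $L=1/(U+r/V)$ and consider the probability vector
\[
(x_{-1},x_0,x_1,\dots,x_N)=L\cdot(\eta,\ r/V,\ u_1,\dots,u_N).
\]
Note that $x_0=r/(r+UV)$. Write $\Delta$ for the difference between a primed quantity and its unprimed version.

\begin{lem}\label{lem:convex}
$\ \ln(r'/r)\,\EE\,\Delta x_0\ \ge\ \frac12\,\EE\big[x_0\,(x_1x_2'-x_1'x_2)^2\,;\ N\ge2\big]$.
\end{lem}

\begin{proof}
Let $g(x)=\ln(x(1-x))$. All logarithms below are integrable, because $\eta>0$. For $i\ge1$, put $v_i=1/(U-u_i+r/V)$. Then
\[
x_i=\frac{u_iv_i}{1+u_iv_i},\qquad L=\frac{v_i}{1+u_iv_i},\qquad x_i(1-x_i)=L\cdot\frac{u_i}{1+u_iv_i}.
\]
By Mecke's formula and \eqref{eq:joint}, expected sums over $i\ge1$ are unchanged when $(u_i,u_i')$ and $(v_i,v_i')$ are exchanged. Hence
\[
\EE\sum_{i\ge1}\Delta x_i\,\Delta g(x_i)=2\,\EE\sum_{i\ge1}\Delta x_i\,\Delta\ln L .
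\]
Similarly $x_0(1-x_0)=rL/(V+r/U)$. Exchanging $(U,U')$ and $(V,V')$ gives
\[
\EE\,\Delta x_0\,\Delta g(x_0)=\ln(r'/r)\,\EE\,\Delta x_0+2\,\EE\,\Delta x_0\,\Delta\ln L .
\]
Finally $\Delta x_{-1}\,\Delta g(x_{-1})\le2\,\Delta x_{-1}\,\Delta\ln x_{-1}=2\,\Delta x_{-1}\,\Delta\ln L$. Add these three relations and use $\sum_i\Delta x_i=0$. We obtain
\[
\ln(r'/r)\,\EE\,\Delta x_0\ge\EE\sum_{i\ge-1}\Delta x_i\,\Delta g(x_i).
\]

For $s\in[0,1]$, set $y_i=x_i+s\Delta x_i$ and $c_i=\Delta x_i/y_i$. Then $\sum_iy_i=1$ and $\sum_iy_ic_i=0$. Expanding the squares shows that
\[
\sum_i\Delta x_i\,\Delta g(x_i)=\int_0^1\sum_iy_ic_i^2\,\frac{1-2y_i}{1-y_i}\,\mathrm ds=\int_0^1\sum_i\frac{y_i}{1-y_i}\sum_{\substack{j<k\\ j,k\ne i}}y_jy_k(c_j-c_k)^2\,\mathrm ds .
\]
All terms on the right are nonnegative. When $N\ge2$, the term $(i,j,k)=(0,1,2)$ is at least $y_0(x_1x_2'-x_1'x_2)^2$. Since $\int_0^1y_0\,\mathrm ds\ge x_0/2$, the lemma follows.
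\end{proof}

\subsection{The limit $\eta\to0$.}

Suppose that $\mu_d$ does not charge the annulus. By \eqref{eq:der} and Lemma \ref{lem:convex}, $F_\eta$ is a convex function of $\ln r$, and so is its decreasing limit $F_0$. By \eqref{eq:SSS}, $F_0$ agrees almost everywhere on the annulus with a harmonic function. It is therefore affine in $\ln r$ on $(r_1,r_2)$. Fix $r<r'$ in this interval. Derivatives of convex functions converge where the limit is differentiable, so $\EE\,\Delta x_0\to0$.

Take a subsequence along which $(u,u')$ converges in law on $[0,\infty]^2$. The limit solves \eqref{eq:joint} with $\eta=0$. We claim that it is nondegenerate. Choose $\Lambda=\Lambda(\eta)$ with $\EE\chi(u/\Lambda)=a_*/2$. The laws of $u/\Lambda$ and $\Lambda u$ form a fixed point of $T_{r,\eta/\Lambda,\eta\Lambda}$. By Lemma \ref{lem:class}, all limit points of both variables are finite, and positive with probability $\theta$. This forces $\Lambda$ to stay bounded away from $0$ and $\infty$. Thus the limiting $u$ is finite and $\PP(u>0)=\theta$, and the same holds for $u'$. By \eqref{eq:joint}, the number $a=\PP(u+u'>0)$ solves $a=1-e^{-da}$, so it also equals $\theta$. Hence $u$ and $u'$ are positive on the same event.

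Now pass to the limit in Lemma \ref{lem:convex}, on the event where $N=2$ and $u_1,u_2,V$ are positive. On this event $x_0,L,L'>0$, and we obtain $u_1/u_1'=u_2/u_2'$ almost surely. By independence, $u=cu'$ almost surely for some constant $c>0$. Therefore $U=cU'$ and $V=cV'$. On the event $\{V=0,\ U>0\}$, which has positive probability, the right-hand side of \eqref{eq:joint} is $(U/r,U'/r')$. The ratio of these coordinates is $cr'/r$, and it must equal $c$. So $r=r'$, a contradiction. \qed

\appendix

\section{Algebraic tools.}\label{app}

We prove Lemma \ref{lem:alg}. The Hermitian matrix $H$ and its resolvent are
\[
H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad\mathcal G=(H-i\eta)^{-1}=\begin{pmatrix}i\bL&\bC^*\\\bC&i\bR\end{pmatrix}.
\]

Item (a) follows from $\cE(f)=f^*\bR^{-1}f$ and the Cauchy--Schwarz inequality. Item (b) follows from the spectral theorem, since $Y^*Y$ and $YY^*$ have the same eigenvalues. Item (c) is read off the diagonal of $\bR^2+\bC\bC^*=\bR/\eta$ and of $\bL^2\le\bL/\eta$.

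For (d), extend $\mathcal G^{(\Gamma)}$ by zeros. By Schur's formula, $\mathcal G-\mathcal G^{(\Gamma)}$ has rank at most $2|\Gamma|$. Its operator norm is at most $2/\eta$, so its trace norm is at most $4|\Gamma|/\eta$. The trace norm bounds the sum of the moduli of the diagonal entries.

For (e), Schur's formula shows that the $2\times2$ block of $\mathcal G$ at the two copies of $x$ is the inverse of
\[
\begin{pmatrix}-iU&\zeta\\\bar\zeta&-iV\end{pmatrix}.
\]

For (f), let $f'$ be the restriction of $f$ to $\Gamma^c$. Dropping the coordinates in $\Gamma$ gives
\[
\cE(f)\ge\eta\|f'\|^2+\eta^{-1}\|Y^{(\Gamma)}f'+g\|^2 .
\]
By the singular value decomposition of $Y^{(\Gamma)}$, the minimum of the right-hand side over $f'$ equals $g^*\bL^{(\Gamma)}g$. \qed

\begin{thebibliography}{LLTTY19}

\bibitem[AB23]{AB} A.~Arras and C.~Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.}, 403, 2023.

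\bibitem[ADK21]{ADK1} J.~Alt, R.~Ducatez and A.~Knowles. Delocalization transition for critical Erd\H{o}s--R\'enyi graphs. \emph{Comm. Math. Phys.}, 388, 2021.

\bibitem[ADK24]{ADK2} J.~Alt, R.~Ducatez and A.~Knowles. Localized phase for the Erd\H{o}s--R\'enyi graph. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem[BC12]{BC} C.~Bordenave and D.~Chafa\"i. Around the circular law. \emph{Probab. Surveys}, 9, 2012.

\bibitem[BL10]{BL} C.~Bordenave and M.~Lelarge. Resolvent of large random graphs. \emph{Random Structures Algorithms}, 37, 2010.

\bibitem[BLS11]{BLS} C.~Bordenave, M.~Lelarge and J.~Salez. The rank of diluted random graphs. \emph{Ann. Probab.}, 39, 2011.

\bibitem[Bol86]{Bol} B.~Bollob\'as. \emph{Combinatorics}. Cambridge University Press, 1986.

\bibitem[BZ26]{BZ} C.~Bordenave and Y.~Zhu. A second eigenvalue lower bound for the directed configuration model. arXiv:2611.07104, 2026.

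\bibitem[Cos17]{Cos} S.~Coste. The spectral gap of sparse random digraphs. arXiv:1708.00530, 2017.

\bibitem[CZ26]{CZ} S.~Coste and Y.~Zhu. The spectral edge of sparse directed Erd\H{o}s--R\'enyi graphs. arXiv:2609.18369, 2026.

\bibitem[EKYY13]{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau and J.~Yin. Spectral statistics of Erd\H{o}s--R\'enyi graphs I: local semicircle law. \emph{Ann. Probab.}, 41, 2013.

\bibitem[He23]{He} Y.~He. Edge universality of sparse Erd\H{o}s--R\'enyi digraphs. Preprint, 2023.

\bibitem[HH26]{HH} Y.~He and J.~Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297, 2026.

\bibitem[HN96]{HN} N.~Hatano and D.~R.~Nelson. Localization transitions in non-Hermitian quantum mechanics. \emph{Phys. Rev. Lett.}, 77, 1996.

\bibitem[HY24]{HY} J.~Huang and H.-T.~Yau. Spectrum of random $d$-regular graphs up to the edge. \emph{Comm. Pure Appl. Math.}, 77, 2024.

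\bibitem[Kar90]{Kar} R.~M.~Karp. The transitive closure of a random digraph. \emph{Random Structures Algorithms}, 1, 1990.

\bibitem[Kle70]{Kle} D.~J.~Kleitman. On a lemma of Littlewood and Offord on the distributions of linear combinations of vectors. \emph{Adv. Math.}, 5, 1970.

\bibitem[LLTTY19]{LLTTY} A.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann and P.~Youssef. Structure of eigenvectors of random regular digraphs. \emph{Trans. Amer. Math. Soc.}, 371, 2019.

\bibitem[MN21]{MN} F.~L.~Metz and I.~Neri. Localization and universality of eigenvectors in directed random graphs. \emph{Phys. Rev. Lett.}, 126, 2021.

\bibitem[RP09]{RP} T.~Rogers and I.~P\'erez Castillo. Cavity approach to the spectral density of non-Hermitian sparse matrices. \emph{Phys. Rev. E}, 79, 2009.

\bibitem[RV15]{RV} M.~Rudelson and R.~Vershynin. Delocalization of eigenvectors of random matrices with independent entries. \emph{Duke Math. J.}, 164, 2015.

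\bibitem[SSS25]{SSS} A.~Sah, J.~Sahasrabudhe and M.~Sawhney. The limiting spectral law for sparse iid matrices. \emph{Forum Math. Pi}, 2025.

\bibitem[Von13]{Von} P.~O.~Vontobel. The Bethe permanent of a nonnegative matrix. \emph{IEEE Trans. Inform. Theory}, 59, 2013.

\end{thebibliography}

\end{document}
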